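\documentclass[a4paper,12pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath, amssymb, amsthm, mathtools}
\usepackage{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
\DeclarePairedDelimiter{\ip}{\langle}{\rangle}
\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\Prob}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\op}{\mathrm{op}}

\title[The central limit theorem for sub-Gaussian vectors]{Optimal rates in the central limit theorem for sub-Gaussian random vectors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
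We prove that the normalized sum of $n$ independent, isotropic, sub-Gaussian random vectors in $\R^d$ is within $O(\sqrt{d/n})$ of the standard Gaussian law in the quadratic Wasserstein distance. This rate is optimal in both $d$ and $n$, and it improves the earlier bounds for this class by a factor $\sqrt d$. We assume neither a density, nor a functional inequality, nor independent coordinates.

We also construct a Gaussian coupling which is accurate in all norms at once. It yields a Berry--Esseen bound of order $\sqrt{d/n}\,\log^2 n$ over convex sets, which is optimal up to the logarithm. Further applications are a dimension-free Wasserstein bound and a central limit theorem over rectangles with a possibly singular covariance matrix.
\end{abstract}

\maketitle

\section{Introduction}
Let $X_1,\ldots,X_n$ be independent random vectors in $\R^d$ which are \emph{isotropic}, i.\,e.\ centered with identity covariance matrix $I$. Put $S_n \coloneqq n^{-1/2}\sum_{i=1}^n X_i$, and let $G$ be a standard Gaussian vector with law $\gamma$. A basic problem of high-dimensional probability is to determine how the distance between the laws of $S_n$ and $G$ depends on $n$ and $d$ jointly. Two standard ways to measure it are
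\[
W_2(S_n,G) \coloneqq \inf \big(\E\abs{S_n-G}^2\big)^{1/2}, \qquad
\Delta(S_n,G) \coloneqq \sup_A \abs{\Prob(S_n\in A)-\gamma(A)}.
\]
Here $\abs{\cdot}$ is the Euclidean norm, the infimum runs over all couplings, and the supremum runs over all convex Borel sets.

Suppose first that the coordinates of each $X_i$ are independent and have bounded fourth moments. Applying the one-dimensional result of Rio \cite{Rio09} to every coordinate gives
\begin{equation}\label{eq:good}
W_2(S_n,G) = O\big(\sqrt{d/n}\big).
\end{equation}
The same rate holds under a dimension-free Poincar\'e inequality \cite{CFP19}. In contrast, if one only knows that $\abs{X_i}$ is of order $\sqrt d$, then the correct rate is
\begin{equation}\label{eq:bad}
W_2(S_n,G) = O\big(d/\sqrt n\big),
\end{equation}
see \cite{Bon20}. It is attained by the uniform distribution on the vectors $\pm\sqrt d\,e_j$, see \cite{Zha18}.

We study the most common hypothesis of high-dimensional statistics. A random vector $X$ is called \emph{$K$-sub-Gaussian} if
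\begin{equation}\label{eq:subg}
\norm{\ip{\theta,X}}_{\psi_2} \le K\abs{\theta} \qquad\text{for all } \theta\in\R^d,
\end{equation}
where $\norm{Y}_{\psi_2} \coloneqq \inf\{t>0 : \E\exp(Y^2/t^2)\le 2\}$. For isotropic $X$ one has $K\ge1$. Condition \eqref{eq:subg} involves one-dimensional marginals only. It allows discrete laws, strongly dependent coordinates, and fluctuations of $\abs{X}$ of order $\sqrt d$. To our knowledge, no bound of smaller order than \eqref{eq:bad} was known for this class. We show that \eqref{eq:good} holds.

Throughout, $C$ and $c$ denote positive absolute constants which may change from line to line, and $\norm{Y}_p \coloneqq (\E\abs{Y}^p)^{1/p}$. Before giving the quantitative statements, we record a simple consequence. It locates, up to a logarithm, the dimension at which the central limit theorem for sub-Gaussian vectors breaks down.

\begin{proposition}\label{prop:threshold}
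For each $n$, let $X_1,\ldots,X_n$ be independent, isotropic, $K$-sub-Gaussian vectors in $\R^{d_n}$, with $K$ fixed. If $d_n = o(n/\log^4 n)$, then $\Delta(S_n,G)\to0$. If $d_n/n \not\to 0$, then there are such vectors, with an absolute constant $K$, for which $\Delta(S_n,G)\not\to0$.
\end{proposition}

\subsection{Main results}
In the following three theorems, $X_1,\ldots,X_n$ are independent, isotropic, $K$-sub-Gaussian vectors in $\R^d$. They need not be identically distributed.

\begin{theorem}\label{thm:W2}
For all $n,d\ge1$,
\[
W_2(S_n,G) \le CK^3\log(2K)\sqrt{\frac dn}.
\]
\end{theorem}

At the cost of a factor $\log n$, the difference $S_n-G$ can be controlled in a much stronger sense. Call $\rho\colon\R^d\to[0,\infty)$ a \emph{gauge} if it is convex and $\rho(\lambda x)=\lambda\rho(x)$ for $\lambda\ge0$. Every seminorm is a gauge.

\begin{theorem}\label{thm:coupling}
There is a coupling of $S_n$ and $G$ such that, simultaneously for all gauges $\rho$, all $\theta\in\R^d$ and all $p\ge1$,
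\begin{align}
\norm{\rho(S_n-G)}_p &\le CK^3\,\frac{\log(2n)}{\sqrt n}\,\sqrt{p+\log d}\;\norm{\rho(G)}_p, \label{eq:gauge}\\
\norm{\ip{\theta,S_n-G}}_p &\le CK^3\,\frac{\log(2n)}{\sqrt n}\;p\,\abs{\theta}. \label{eq:direction}
\end{align}
\end{theorem}

Adapting the gauge to a given convex set leads to a Berry--Esseen inequality.

\begin{theorem}\label{thm:convex}
For all $n,d\ge1$,
\[
\Delta(S_n,G) \le CK^3\log^2(2n)\sqrt{\frac dn}.
\]
\end{theorem}

\begin{remark*}
By Proposition \ref{prop:lower}, the factor $\sqrt{d/n}$ cannot be improved in Theorem \ref{thm:W2}, nor in Theorem \ref{thm:convex} for $2\le d\le n$. We do not know whether the factors $\log(2n)$ in Theorems \ref{thm:coupling} and \ref{thm:convex} can be removed, and we do not claim that the dependence on $K$ is optimal.
\end{remark*}

\subsection{Related work}
For i.i.d.\ summands with $\abs{X_i}\le\beta$, Zhai \cite{Zha18} bounded $W_2(S_n,G)$ by a multiple of $\beta\sqrt{d/n}\,\log n$. Eldan, Mikulincer and Zhai \cite{EMZ20} lowered $\log n$ to $\sqrt{\log n}$. Bonis \cite{Bon20} removed the logarithm and replaced boundedness by a fourth moment condition. Isotropy forces $\beta\ge\sqrt d$ and $\E\abs{X_i}^4\ge d^2$, and these results do not go below \eqref{eq:bad}. The rate \eqref{eq:good} has been obtained through Stein kernels by Ledoux, Nourdin and Peccati \cite{LNP15}, Courtade, Fathi and Pananjady \cite{CFP19}, and Fathi \cite{Fat19}. That approach requires the summands to have a Stein kernel, which excludes all finitely supported laws.

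For convex sets, the inequality of Bentkus \cite{Ben03} gives $\Delta(S_n,G)=O(d^{7/4}/\sqrt n)$ in our setting. The results of Zhai \cite{Zha18} and of Fang and Koike \cite{FK24a} give convergence for $d=o(n^{2/5})$, up to logarithms. Theorem \ref{thm:convex} raises the exponent $2/5$ to the optimal value $1$. We stress that these earlier theorems hold under weaker assumptions than \eqref{eq:subg}.

Our starting point is recent work on sub-Gaussian vectors. Building on Talagrand's majorizing measure theorem \cite{Tal87}, van Handel \cite{vH25} proved that such vectors are dominated by Gaussian ones in the convex order. In their solution of Talagrand's convexity problem, Hua, Song and Tudose \cite{HST26} realized this domination by a martingale coupling with uniformly log-concave conditional laws. Thus one can add to $X_i$ a dependent vector $\xi_i$ so that $X_i+\xi_i$ is exactly Gaussian.

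We apply Stein kernels to these complements $\xi_i$ rather than to the summands. The kernel is given by a formula of Chatterjee \cite{Cha09}, and the passage from a kernel to a transport bound follows \cite{LNP15}. As in Lindeberg's method and in \cite{Zha18}, the summands which have already been replaced by Gaussians serve to smooth the next ones. The logarithm lost in this scheme is then recovered by a self-bounding argument, in the spirit of the inductive proofs of the Berry--Esseen theorem such as \cite{Bol84}.

\subsection{Outline}
Section \ref{sec:appl} contains applications, the lower bounds and the proof of Proposition \ref{prop:threshold}. The complements $\xi_i$ are constructed in Section \ref{sec:complement}. Sections \ref{sec:blocks}, \ref{sec:log} and \ref{sec:convex} prove Theorems \ref{thm:coupling}, \ref{thm:W2} and \ref{thm:convex}, in this order. An estimate for Gaussian convolutions is deferred to Appendix \ref{sec:fisher}.

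\section{Applications}\label{sec:appl}
In the first two subsections, $X_1,\ldots,X_n$ are independent centered vectors in $\R^N$ with a common covariance matrix $\Sigma$ of rank $d\ge1$, and
\begin{equation}\label{eq:aniso}
\norm{\ip{\theta,X_i}}_{\psi_2}\le K\ip{\theta,\Sigma\theta}^{1/2}\qquad\text{for all }\theta\in\R^N.
\end{equation}
Write $\Sigma=QQ^T$ with an $N\times d$ matrix $Q$. Then $X_i=Q\tilde X_i$, where the $\tilde X_i$ are independent, isotropic and $K$-sub-Gaussian in $\R^d$. Couple their normalized sum $\tilde S_n$ with $G$ by Theorem \ref{thm:coupling}. This couples $S_n=Q\tilde S_n$ with $G_\Sigma\coloneqq QG\sim\mathcal N(0,\Sigma)$.

\subsection{Norms of a sum with arbitrary covariance}

\begin{corollary}
Assume \eqref{eq:aniso}. Then
\[
W_2(S_n,G_\Sigma)\le CK^3\log(2n)\sqrt{\frac{\operatorname{tr}\Sigma}{n}},
\]
and every norm $\norm{\cdot}$ on $\R^N$ satisfies
\[
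\Big\lvert\frac{\E\norm{S_n}}{\E\norm{G_\Sigma}}-1\Big\rvert\le CK^3\log(2n)\sqrt{\frac{\log(2d)}{n}}.
\]
\end{corollary}

\begin{proof}
For the first bound, apply \eqref{eq:direction} with $p=2$ to the rows of $Q$ and sum the squares. For the second, apply \eqref{eq:gauge} with $p=1$ and $\rho(x)=\norm{Qx}$.
\end{proof}

The dimension cannot be dropped from the second bound. If the $X_i$ are uniform on $\{-1,1\}^d$, then $\norm{S_n}_\infty\le\sqrt n$, whereas $\E\norm{G}_\infty$ is of order $\sqrt{\log(2d)}$.

\subsection{Rectangles and singular covariance matrices}
Over rectangles, the rate $n^{-1/2}$ is known up to logarithms when the least eigenvalue of the correlation matrix is bounded below \cite{CCK23}, and for log-concave summands \cite{FK24b}. Under \eqref{eq:aniso}, neither assumption is needed.

\begin{corollary}
Assume \eqref{eq:aniso} and $N\ge2$. For every product $A$ of $N$ closed intervals,
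\[
\abs{\Prob(S_n\in A)-\Prob(G_\Sigma\in A)}\le CK^3\,\frac{\sqrt{\log N}\,\log(Nn)\log(2n)}{\sqrt n}.
\]
\end{corollary}

\begin{proof}
Coordinates of variance zero vanish for both vectors and can be discarded. After rescaling, the remaining rows of $Q$ are unit vectors. Use \eqref{eq:direction} with $p=1+\log(Nn)$, Markov's inequality and a union bound. With probability at least $1-1/n$,
\[
\norm{S_n-G_\Sigma}_\infty\le\delta\coloneqq CK^3p\log(2n)/\sqrt n .
\]
Nazarov's inequality \cite{Naz03}, in the form of \cite[Lemma A.1]{CCK17}, states that for jointly Gaussian standard variables $Y_1,\ldots,Y_k$ and any $a\in\R^k$,
\[
\Prob(Y_j\le a_j+\delta\text{ for all }j)-\Prob(Y_j\le a_j\text{ for all }j)\le C\delta\sqrt{\log(2k)}.
\]
Apply it to the coordinates of $(G_\Sigma,-G_\Sigma)$. Moving all faces of $A$ outwards or inwards by $\delta$ then changes its Gaussian probability by at most $C\delta\sqrt{\log N}$, and the claim follows.
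\end{proof}

\subsection{Two extremal examples}

\begin{proposition}\label{prop:lower}
For every $d\ge2$ there are two isotropic, $C$-sub-Gaussian laws on $\R^d$ such that i.i.d.\ summands satisfy, for all $n\ge1$,
\[
W_2(S_n,G)\ge c\sqrt{d/n}\qquad\text{and}\qquad\Delta(S_n,G)\ge c\min\big(1,\sqrt{d/n}\big),
\]
respectively.
\end{proposition}

\begin{proof}
For the first bound, take the uniform law on $\{-1,1\}^d$. Each coordinate of $S_n$ lies in a fixed translate of $2n^{-1/2}\mathbb Z$. The mean squared distance of a standard normal variable from such a set is at least $c/n$.

For the second, let $k=d-1$ and $X=(\varepsilon,\sqrt{1+\varepsilon/2}\,Z)$. Here $\varepsilon$ is a symmetric sign and $Z$ is an independent standard Gaussian vector in $\R^k$. Write $S_n=(\eta,S')$. Given the signs, $S'$ is centered Gaussian with covariance $(1+\eta/(2\sqrt n))I$. The function $q(u)\coloneqq\Prob((1+u)\abs{Z}^2\le k)$ is decreasing. The two convex sets $A_\pm\coloneqq\{(x_1,x'):\pm x_1>0,\ \abs{x'}^2\le k\}$ have the same Gaussian measure, while by the symmetry of $\eta$,
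\begin{align*}
\Prob(S_n\in A_-)-\Prob(S_n\in A_+)
&=\E 1_{\{\eta>0\}}\Big(q\Big(-\frac{\eta}{2\sqrt n}\Big)-q\Big(\frac{\eta}{2\sqrt n}\Big)\Big)\\
&\ge\Prob(\eta\ge1/2)\Big(q(0)-q\Big(\frac1{4\sqrt n}\Big)\Big).
\end{align*}
The Paley--Zygmund inequality gives $\Prob(\eta\ge1/2)\ge3/32$. The density of $\abs{Z}^2$ is at least $c/\sqrt k$ on $[k-\sqrt k/2,k]$. Hence the last factor is at least $c\min(1,\sqrt{k/n})$.
\end{proof}

Proposition \ref{prop:threshold} follows from Theorem \ref{thm:convex} and the second example.

\section{Completing a sub-Gaussian vector to a Gaussian vector}\label{sec:complement}
The sub-Gaussian assumption enters our proofs through the following result.

\begin{theorem}[\cite{vH25}]\label{thm:vH}
There is an absolute constant $C_0$ such that every centered $K$-sub-Gaussian vector $X$ in $\R^d$ satisfies $\E f(X)\le\E f(C_0KG)$ for all convex $f\colon\R^d\to\R$.
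\end{theorem}

From now on we fix the integer
\[
L\coloneqq\max\big(4,\lceil4C_0^2K^2\rceil\big)\le CK^2 .
\]
In this section $X$ is isotropic and $K$-sub-Gaussian, and it takes finitely many values $x_1,\ldots,x_J$ with positive probabilities $p_1,\ldots,p_J$. Let $Y\sim\mathcal N(0,LI)$. By Theorem \ref{thm:vH} and Jensen's inequality,
\begin{equation}\label{eq:cx}
\E f(2X)\le\E f(Y)\qquad\text{for all convex }f.
\end{equation}
The next lemma is a version of the coupling of Hua, Song and Tudose \cite{HST26}. We include a proof, which the factor $2$ in \eqref{eq:cx} makes short.

\begin{lemma}\label{lem:HST}
There are positive log-concave functions $f_1,\ldots,f_J$ on $\R^d$ with $\sum_jf_j=1$ such that $\E f_j(Y)=p_j$ and $\E Yf_j(Y)=p_jx_j$ for all $j$.
\end{lemma}

\begin{proof}
For a tuple $a=(a_1,\ldots,a_J)$ of affine functions on $\R^d$, put
\[
\Phi(a)\coloneqq\E\log\sum_je^{a_j(Y)}-\sum_jp_ja_j(x_j).
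\]
Since $X$ and $Y$ are centered, $\Phi$ does not change if the same affine function is added to every $a_j$. To find a global minimum, we may therefore restrict $\Phi$ to the subspace $\mathcal V\coloneqq\{a:\sum_jp_ja_j=0\}$.

Let $a\in\mathcal V$ and $a_*\coloneqq\max_ja_j$. Then $a_*$ is convex and nonnegative. As $\sum_jp_ja_j(0)=0$, inequality \eqref{eq:cx} gives
\[
\sum_jp_ja_j(x_j)=\frac12\sum_jp_ja_j(2x_j)\le\frac12\E a_*(2X)\le\frac12\E a_*(Y).
\]
Consequently $\Phi(a)\ge\frac12\E a_*(Y)$. The right-hand side is continuous and positively homogeneous on $\mathcal V$. If it vanishes, then $a_j\le0$ for all $j$, which on $\mathcal V$ forces $a=0$. Thus $\Phi$ is coercive on $\mathcal V$ and has a global minimizer $a$.

Set $f_j\coloneqq e^{a_j}/\sum_ke^{a_k}$. These functions are log-concave because $\log\sum_ke^{a_k}$ is convex. The derivatives of $\Phi$ with respect to the constant and the linear part of $a_j$ are $\E f_j(Y)-p_j$ and $\E Yf_j(Y)-p_jx_j$, and both vanish.
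\end{proof}

We combine this with two classical facts. The first is Caffarelli's contraction theorem \cite{Caf00}: a probability measure with a log-concave density with respect to $\gamma$ is the image of $\gamma$ under a $1$-Lipschitz map. The second is the Gaussian covariance identity, see e.\,g.\ \cite{BGH01}. Let $Z,Z'$ be standard Gaussian vectors and let $\zeta$ be uniform on $[0,1]$, all independent. With $\hat Z\coloneqq\zeta Z+\sqrt{1-\zeta^2}\,Z'$, all Lipschitz functions $f,g$ satisfy
\begin{equation}\label{eq:cov}
\operatorname{Cov}(f(Z),g(Z))=\E\ip{\nabla f(\hat Z),\nabla g(Z)}.
\end{equation}

\begin{proposition}\label{prop:complement}
There are a random vector $\xi$ and a random $d\times d$ matrix $\tau$, defined jointly with $X$, with the following properties.
\begin{enumerate}
\item $X+\xi\sim\mathcal N(0,LI)$.
\item For every $j$ and every $C^1$ function $\psi\colon\R^d\to\R$ with bounded gradient,
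\[
\E\big(\xi\,\psi(\xi)\mid X=x_j\big)=\E\big(\tau\nabla\psi(\xi)\mid X=x_j\big).
\]
\item $\norm{\tau}_\op\le L$ almost surely, and $\E\tau=(L-1)I$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\nu_j$ be the probability measure with density $f_j/p_j$ with respect to $\mathcal N(0,LI)$. It has mean $x_j$, and $\sum_jp_j\nu_j=\mathcal N(0,LI)$. By Caffarelli's theorem and scaling, there is a $\sqrt L$-Lipschitz map $T_j$ with $x_j+T_j(Z)\sim\nu_j$. In particular, $\E T_j(Z)=0$.

Take $(Z,\hat Z)$ independent of $X$. On the event $\{X=x_j\}$ define
\[
\xi\coloneqq T_j(Z),\qquad\tau\coloneqq DT_j(\hat Z)\,DT_j(Z)^T,
\]
where $DT_j$ is the Jacobian matrix. Property (1) and the bound on $\norm{\tau}_\op$ are immediate. Property (2) is \eqref{eq:cov} with $g=\psi\circ T_j$ and $f$ a coordinate of $T_j$. Choosing $\psi$ linear gives $\E\tau=\E\xi\xi^T$. Finally, $\E(\xi\mid X)=0$, so (1) yields $LI=\E XX^T+\E\xi\xi^T=I+\E\tau$.
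\end{proof}

\section{Replacing blocks of summands: Proof of Theorem \ref{thm:coupling}}\label{sec:blocks}
We first reduce Theorems \ref{thm:W2} and \ref{thm:coupling} to finitely supported summands. Take the conditional expectations of $X_i$ along an increasing sequence of finite $\sigma$-algebras generating $\sigma(X_i)$. They are centered and $K$-sub-Gaussian, and they converge to $X_i$ in $L^2$. In particular, their covariance matrices tend to $I$. Multiplying by the inverse square roots of these matrices, we eventually obtain isotropic, $2K$-sub-Gaussian, finitely supported vectors which converge to $X_i$ in $L^2$.

Theorem \ref{thm:W2} passes to this limit. For Theorem \ref{thm:coupling}, the approximating couplings form a tight sequence. The left-hand sides of \eqref{eq:gauge} and \eqref{eq:direction} are lower semicontinuous under weak convergence, so any limit point is a coupling as required. Hence, in this section and the next, \emph{all $X_i$ are finitely supported}.

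Our couplings come from the superposition principle.

\begin{theorem}[{\cite[Theorem 8.2.1]{AGS08}}]\label{thm:AGS}
Let $(\mu_u)_{u\in[0,1]}$ be a weakly continuous family of probability measures on $\R^d$. Let $b_u(x)$ be a Borel vector field with $\int_0^1\int\abs{b_u}^2\,d\mu_u\,du<\infty$. Suppose that for every $\varphi\in C_c^\infty(\R^d)$, the map $u\mapsto\int\varphi\,d\mu_u$ is absolutely continuous with derivative $\int\ip{b_u,\nabla\varphi}\,d\mu_u$. Then there is a random continuous path $(\omega_u)_{u\in[0,1]}$ with $\omega_u\sim\mu_u$ for all $u$ and $\omega_1-\omega_0=\int_0^1b_u(\omega_u)\,du$ almost surely.
\end{theorem}

The following proposition is the main step. It replaces $m$ summands by a Gaussian vector at a cost which does not grow with $m$, provided enough Gaussian noise is present.

\begin{proposition}\label{prop:step}
Let $X_1,\ldots,X_m$ be isotropic, $K$-sub-Gaussian and finitely supported. Let $R$ be a finitely supported random vector and $Z$ a standard Gaussian vector, and assume that all these vectors are independent. For every $s\ge mL$ there is a coupling of
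\[
U\overset{d}{=}R+\sum_{i=1}^mX_i+\sqrt{s+m(L-1)}\,Z\qquad\text{and}\qquad U'\overset{d}{=}R+\sqrt{s+mL}\,Z
\]
such that for all gauges $\rho$, all $\theta\in\R^d$ and all $p\ge1$,
\begin{align}
\norm{\rho(U-U')}_p&\le C\sqrt{L(p+\log d)}\;\norm{\rho(G)}_p,\label{eq:step1}\\
\norm{\ip{\theta,U-U'}}_p&\le C\sqrt L\,p\,\abs{\theta},\label{eq:step2}\\
\E\abs{U-U'}^2&\le\frac L4\,\E\big\lvert\E(Z\mid R+\sqrt sZ)\big\rvert^2.\label{eq:step3}
\end{align}
\end{proposition}

\begin{proof}
Take triples $(X_i,\xi_i,\tau_i)$ from Proposition \ref{prop:complement} and a further standard Gaussian vector $Z'$, such that the triples, $R$, $Z$ and $Z'$ are independent.

\textbf{Step 1.} For $u\in[0,1]$ put
\[
V_u\coloneqq R+\sum_{i=1}^m\big(X_i+\sqrt u\,\xi_i\big)+\sqrt{(1-u)m(L-1)}\,Z',\qquad F_u\coloneqq V_u+\sqrt sZ.
\]
Then $F_0$ has the law of $U$. By Proposition \ref{prop:complement} (1), $F_1$ has the law of $U'$. Define
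\[
M\coloneqq\frac1{L\sqrt m}\sum_{i=1}^m\big(\tau_i-(L-1)I\big),\qquad\kappa\coloneqq\frac{L\sqrt m}{2\sqrt s}\le\frac{\sqrt L}2 .
\]
For $\varphi\in C_c^\infty(\R^d)$ and $0<u<1$ we have
\begin{align*}
\frac d{du}\E\varphi(F_u)
&=\frac1{2\sqrt u}\sum_{i=1}^m\E\ip{\xi_i,\nabla\varphi(F_u)}-\frac{\sqrt{m(L-1)}}{2\sqrt{1-u}}\E\ip{Z',\nabla\varphi(F_u)}\\
&=\frac12\sum_{i=1}^m\E\ip[\big]{\tau_i-(L-1)I,\nabla^2\varphi(F_u)}_{\mathrm{HS}}\\
&=\E\ip{\kappa MZ,\nabla\varphi(F_u)},
\end{align*}
where $\ip{\cdot,\cdot}_{\mathrm{HS}}$ is the Hilbert--Schmidt scalar product. The second line uses Gaussian integration by parts in $Z'$, together with Proposition \ref{prop:complement} (2), applied conditionally on $X_i$, the other triples, $R$, $Z$ and $Z'$. The third line is Gaussian integration by parts in $Z$, which is independent of $(M,V_u)$.

\textbf{Step 2.} Let $b_u(x)\coloneqq\E(\kappa MZ\mid F_u=x)$. If $g_s$ denotes the density of $\mathcal N(0,sI)$, a continuous version of this field is
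\[
b_u(x)=\frac{\kappa\,\E M(x-V_u)\,g_s(x-V_u)}{\sqrt s\;\E g_s(x-V_u)}.
\]
Since $M$ is bounded, Step 1 shows that Theorem \ref{thm:AGS} applies to the laws of the $F_u$. We take $(U,U')\coloneqq(\omega_0,\omega_1)$. For any gauge $\rho$, the inequalities of Jensen and Minkowski give
\begin{equation}\label{eq:path}
\norm{\rho(U-U')}_p\le\int_0^1\norm{\rho(-b_u(F_u))}_p\,du\le\kappa\norm{\rho(-MZ)}_p=\kappa\norm{\rho(MZ)}_p .
\end{equation}

\textbf{Step 3.} By Proposition \ref{prop:complement} (3), $\sqrt m\,M$ is a sum of $m$ independent centered matrices of operator norm at most $2$. The matrix Hoeffding inequality \cite[Theorem 1.3]{Tro12}, applied to their self-adjoint dilations, gives $\Prob(\norm{M}_\op\ge t)\le2de^{-t^2/32}$. Hence the $L^p$ norm of $\norm{M}_\op$ is at most $C\sqrt{p+\log d}$.

For fixed $M$, the vector $\norm{M}_\op G$ is distributed as $MZ$ plus an independent centered Gaussian vector. As $\rho^p$ is convex, we get $\E(\rho(MZ)^p\mid M)\le\norm{M}_\op^p\E\rho(G)^p$. Together with \eqref{eq:path}, this proves \eqref{eq:step1}.

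Next, by independence,
\begin{equation}\label{eq:MM}
\E\abs{M\theta}^2\le\frac1{L^2m}\sum_{i=1}^m\E\abs{\tau_i\theta}^2\le\abs{\theta}^2\qquad\text{for all }\theta\in\R^d,
\end{equation}
and the same holds for $M^T$. Changing one $\tau_i$ changes $\abs{M^T\theta}$ by at most $2\abs{\theta}/\sqrt m$. By the bounded differences inequality, the $L^p$ norm of $\abs{M^T\theta}$ is therefore at most $C\sqrt p\,\abs{\theta}$. Given $M$, the variable $\ip{\theta,MZ}$ is centered normal with variance $\abs{M^T\theta}^2$. So \eqref{eq:path} with $\rho=\abs{\ip{\theta,\cdot}}$ proves \eqref{eq:step2}.

\textbf{Step 4.} Let $\mathcal F$ be the $\sigma$-algebra generated by the triples, by $Z'$ and by the sum $R+\sqrt sZ$. Both $F_u$ and $M$ are $\mathcal F$-measurable. By independence,
\[
\E(Z\mid\mathcal F)=\E(Z\mid R+\sqrt sZ)\eqqcolon w .
\]
Thus $b_u(F_u)=\E(\kappa Mw\mid F_u)$. Since $w$ is independent of $M$, inequality \eqref{eq:MM} gives $\E\abs{b_u(F_u)}^2\le\kappa^2\E\abs{w}^2$. The first inequality in \eqref{eq:path}, with $\rho=\abs{\cdot}$ and $p=2$, now proves \eqref{eq:step3}.
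\end{proof}

We apply Proposition \ref{prop:step} to blocks of geometrically increasing length. Start with $j_0\coloneqq0$ and write $t_k\coloneqq j_k+2L$. As long as $j_k<n$, put
\[
m_k\coloneqq\min\big(\lfloor t_k/(2L)\rfloor,\,n-j_k\big)\ge1,\qquad j_{k+1}\coloneqq j_k+m_k,\qquad s_k\coloneqq t_k-m_k(L-1).
\]
Let $\ell$ be the index with $j_\ell=n$. Since $L\ge4$, for $k<\ell$ we have
\begin{equation}\label{eq:sk}
m_kL\le t_k/2\le s_k\le t_k\le n+2L,\qquad t_{k+1}\le\tfrac98t_k .
\end{equation}
For $k<\ell-1$ we also have $t_{k+1}\ge(1+\frac1{4L})t_k\ge e^{1/(5L)}t_k$. It follows that
\begin{equation}\label{eq:count}
\ell\le CL\log(2n),\qquad\#\{k<\ell:2^a\le t_k<2^{a+1}\}\le5L\quad\text{for all integers }a\ge0.
\end{equation}

For $0\le k\le\ell$, let $U_k$ be distributed as $\sum_{i>j_k}X_i+\sqrt{t_k}\,Z$, with $Z$ independent of the summands. Note that $s_k+m_k(L-1)=t_k$ and $s_k+m_kL=t_{k+1}$. Hence Proposition \ref{prop:step} couples $U_k$ with $U_{k+1}$, if we apply it to the summands with $j_k<i\le j_{k+1}$ and to
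\[
s=s_k,\qquad R=R_k\coloneqq\sum_{i>j_{k+1}}X_i .
\]
At the two ends, $U_0$ is obtained from $\sqrt nS_n$, and $U_\ell$ from $\sqrt nG$, by adding an independent $\mathcal N(0,2LI)$ vector. Gluing these couplings, we realize all vectors on one probability space, where
\begin{equation}\label{eq:telescope}
\sqrt n(S_n-G)=(\sqrt nS_n-U_0)+\sum_{k<\ell}(U_k-U_{k+1})+(U_\ell-\sqrt nG).
\end{equation}
The first and the last term have law $\mathcal N(0,2LI)$.

\begin{proof}[Proof of Theorem \ref{thm:coupling}]
Gauges are subadditive, so \eqref{eq:telescope} and \eqref{eq:step1} give
\[
\sqrt n\,\norm{\rho(S_n-G)}_p\le\Big(2\sqrt{2L}+C\ell\sqrt{L(p+\log d)}\Big)\norm{\rho(G)}_p .
\]
By \eqref{eq:count} and $L\le CK^2$, this implies \eqref{eq:gauge}. Using \eqref{eq:step2} in place of \eqref{eq:step1} gives \eqref{eq:direction}.
\end{proof}

\section{Removing the logarithm: Proof of Theorem \ref{thm:W2}}\label{sec:log}
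The logarithm in Theorem \ref{thm:coupling} counts the blocks. Inequality \eqref{eq:step3} shows that a block is cheap whenever $Z$ is hard to recover from $R+\sqrt sZ$. This is the case if $R$ is close to a Gaussian vector of variance much larger than $s$. As $R$ is again a sum of the $X_i$, the error can be bounded in terms of itself.

\begin{proof}[Proof of Theorem \ref{thm:W2}]
Define the finite number
\[
D\coloneqq\frac1{\sqrt d}\max_{0\le j\le n}W_2\Big(\sum_{i>j}X_i,\ \sqrt{n-j}\,G\Big).
\]
It suffices to prove that $D\le CL^{3/2}\log L$.

\textbf{Step 1.} Fix $k<\ell$ and let $w_k\coloneqq\E(Z\mid R_k+\sqrt{s_k}Z)$. The vector $R_k$ has covariance $r_kI$ with $r_k\coloneqq n-j_{k+1}$, and $W_2(R_k,\sqrt{r_k}\,G)\le D\sqrt d$. Lemma \ref{lem:fisher} gives
\[
\frac{\E\abs{w_k}^2}d\le\frac{2s_k}{2r_k+s_k}+\frac{4D^2}{s_k}.
\]
By \eqref{eq:sk} we have $s_k\ge\frac49t_{k+1}$, and so $2r_k+s_k\ge\frac49(r_k+t_{k+1})=\frac49(n+2L)$. We also have $t_k/2\le s_k\le t_k$ and, by Jensen's inequality, $\E\abs{w_k}^2\le d$. Therefore
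\begin{equation}\label{eq:wk}
\Big(\frac{\E\abs{w_k}^2}d\Big)^{1/2}\le3\sqrt{\frac{t_k}{n+2L}}+\min\Big(1,\frac{3D}{\sqrt{t_k}}\Big).
\end{equation}

\textbf{Step 2.} Group the indices $k$ according to the dyadic interval containing $t_k$. By \eqref{eq:count}, the sum of the right-hand sides of \eqref{eq:wk} is at most
\[
5L\sum_{a:\,2^a\le n+2L}3\sqrt{\frac{2^{a+1}}{n+2L}}+5L\sum_{a\ge0}\min\big(1,3D\,2^{-a/2}\big)\le CL\log(2+D).
\]
Combining this with \eqref{eq:telescope} and \eqref{eq:step3}, we find an absolute constant $C_1\ge1$ such that
\begin{equation}\label{eq:self}
\frac1{\sqrt d}W_2\Big(\sum_{i=1}^nX_i,\ \sqrt n\,G\Big)\le2\sqrt{2L}+\frac{\sqrt L}2\,CL\log(2+D)\le C_1L^{3/2}\log(2+D).
\end{equation}

\textbf{Step 3.} For each $j<n$, apply \eqref{eq:self} to the family $X_{j+1},\ldots,X_n$. The maximum associated with this family is at most $D$. Taking the maximum over $j$ yields
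\[
D\le\lambda\log(2+D),\qquad\lambda\coloneqq C_1L^{3/2}.
\]
If $D\ge2$, then $\log(2+D)\le\sqrt{2D}$, and hence $D\le2\lambda^2$. The last bound is trivial for $D<2$. Thus $D\le\lambda\log(2+2\lambda^2)\le CL^{3/2}\log L$.
\end{proof}

\section{Convex sets: Proof of Theorem \ref{thm:convex}}\label{sec:convex}
Let $B$ be the closed Euclidean unit ball. For a convex set $A$ and $t>0$, write $A^{-t}\coloneqq\{x:x+tB\subseteq A\}$. Ball's bound on the Gaussian perimeter of convex sets \cite{Bal93} implies (see \cite{Ben03})
\begin{equation}\label{eq:ball}
\gamma(A+tB)-\gamma(A^{-t})\le Cd^{1/4}t .
\end{equation}
Moreover, Pinsker's inequality for $\mathcal N(0,\lambda^{-2}I)$ and $\gamma$ shows that
\begin{equation}\label{eq:dilate}
\abs{\gamma(\lambda A)-\gamma(A)}\le C\sqrt d\,\abs{\lambda-1}\qquad\text{for }\lambda\in[1/2,3/2].
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:convex}]
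We may assume $n\ge3$ and $d\le n$, since otherwise the claim is trivial. By inner regularity, and because the convex hull of a compact set is compact, it suffices to treat nonempty compact convex sets $A$. Couple $S_n$ and $G$ by Theorem \ref{thm:coupling}, and put $r\coloneqq\sqrt{2\log n}$.

\textbf{Step 1.} Suppose that $\gamma(A)\ge1/n$, and let $A'\coloneqq A+3rB$. The set $A$ meets $rB$, for otherwise it would lie in a half-space of measure less than $e^{-r^2/2}=1/n$. Hence $2rB\subseteq A'$. The Gaussian isoperimetric inequality gives $\gamma(A')\ge1/2$.

The gauge $\rho(x)\coloneqq\inf\{t>0:x\in tA'\}$ is therefore $(2r)^{-1}$-Lipschitz, and $\rho(G)$ has a median which is at most $1$. For $p\coloneqq\log n$, Gaussian concentration yields $\norm{\rho(G)}_p\le1+C\sqrt p/r\le C$. Apply \eqref{eq:gauge} to $\rho$ and to $\rho(-\,\cdot)$, and use Markov's inequality. We obtain
\begin{equation}\label{eq:inA}
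\Prob(S_n-G\notin\delta A')\le\frac1n,\qquad\Prob(G-S_n\notin\delta A')\le\frac1n,\qquad\delta\coloneqq CK^3\frac{\log^{3/2}n}{\sqrt n}.
\end{equation}
The number $\delta$ does not depend on $A$. If $\delta>1/2$, the theorem is trivial, so assume $\delta\le1/2$.

\textbf{Step 2.} By convexity, $A+\delta A'=(1+\delta)A+3\delta rB$. Thus \eqref{eq:inA}, \eqref{eq:ball} and \eqref{eq:dilate} give
\[
\Prob(S_n\in A)\le\gamma(A+\delta A')+\frac1n\le\gamma(A)+C\delta\big(\sqrt d+rd^{1/4}\big)+\frac1n .
\]
Conversely, let $A''\coloneqq((1-\delta)A)^{-3\delta r}$. Then $A''+\delta A'\subseteq(1-\delta)A+\delta A=A$, and the same three inequalities give
\[
\Prob(S_n\in A)\ge\gamma(A'')-\frac1n\ge\gamma(A)-C\delta\big(\sqrt d+rd^{1/4}\big)-\frac1n .
\]
In both cases the error is at most $\varepsilon\coloneqq CK^3\log^2(2n)\sqrt{d/n}$.

\textbf{Step 3.} If $\gamma(A)<1/n$, choose $t>0$ with $\gamma(A+tB)=1/n$, which is possible by continuity. Step 2 applied to $A+tB$ gives $\Prob(S_n\in A)\le1/n+\varepsilon$. Hence $\abs{\Prob(S_n\in A)-\gamma(A)}\le1/n+\varepsilon$, which completes the proof.
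\end{proof}

\appendix
\section{An estimate for Gaussian convolutions}\label{sec:fisher}
The following lemma combines standard facts about differential entropy and Fisher information, for which we refer to \cite{DCT91}.

\begin{lemma}\label{lem:fisher}
Let $R$ be a finitely supported centered vector in $\R^d$ with covariance $rI$, where $r\ge0$. Let $Z$ be an independent standard Gaussian vector. Then for every $s>0$,
\[
\E\big\lvert\E(Z\mid R+\sqrt sZ)\big\rvert^2\le\frac{2ds}{2r+s}+\frac4s\,W_2(R,\sqrt r\,G)^2 .
\]
\end{lemma}

\begin{proof}
Let $q_t$ be the density of $R+\sqrt tZ$, and put
\[
h(t)\coloneqq-\int q_t\log q_t,\qquad\mathcal J(t)\coloneqq\int\abs{\nabla\log q_t}^2q_t .
\]
Differentiating the Gaussian kernel shows that $\E(Z\mid R+\sqrt sZ=x)=-\sqrt s\,\nabla\log q_s(x)$. The quantity to be estimated is thus $s\mathcal J(s)$. De Bruijn's identity states that $h'=\mathcal J/2$, and convolution does not increase the Fisher information. Consequently,
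\begin{equation}\label{eq:debruijn}
\frac s4\,\mathcal J(s)\le h(s)-h(s/2).
\end{equation}

Since $q_t$ is centered with covariance $(r+t)I$, we have
\[
h(t)=\frac d2\log\big(2\pi e(r+t)\big)-H(t),
\]
where $H(t)\ge0$ is the relative entropy of $q_t$ with respect to $\mathcal N(0,(r+t)I)$. The relative entropy of $\mathcal N(x,tI)$ with respect to $\mathcal N(y,tI)$ equals $\abs{x-y}^2/(2t)$. Average over an optimal coupling of $R$ and $\sqrt r\,G$. The joint convexity of relative entropy then gives $H(t)\le W_2(R,\sqrt r\,G)^2/(2t)$. Hence
\[
h(s)-h(s/2)\le\frac d2\log\frac{r+s}{r+s/2}+H(s/2)\le\frac d2\cdot\frac s{2r+s}+\frac{W_2(R,\sqrt r\,G)^2}s .
\]
Inserting this into \eqref{eq:debruijn} proves the lemma.
\end{proof}

\begin{thebibliography}{EMZ20}

\bibitem[AGS08]{AGS08} L.~Ambrosio, N.~Gigli and G.~Savar\'e. \emph{Gradient flows in metric spaces and in the space of probability measures}. 2nd ed., Birkh\"auser, 2008.

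\bibitem[Bal93]{Bal93} K.~Ball. The reverse isoperimetric problem for Gaussian measure. \emph{Discrete Comput. Geom.} 10 (1993).

\bibitem[Ben03]{Ben03} V.~Bentkus. On the dependence of the Berry--Esseen bound on dimension. \emph{J. Statist. Plann. Inference} 113 (2003).

\bibitem[BGH01]{BGH01} S.~G.~Bobkov, F.~G\"otze and C.~Houdr\'e. On Gaussian and Bernoulli covariance representations. \emph{Bernoulli} 7 (2001).

\bibitem[Bol84]{Bol84} E.~Bolthausen. An estimate of the remainder in a combinatorial central limit theorem. \emph{Z. Wahrsch. Verw. Gebiete} 66 (1984).

\bibitem[Bon20]{Bon20} T.~Bonis. Stein's method for normal approximation in Wasserstein distances with application to the multivariate central limit theorem. \emph{Probab. Theory Related Fields} 178 (2020).

\bibitem[Caf00]{Caf00} L.~A.~Caffarelli. Monotonicity properties of optimal transportation and the FKG and related inequalities. \emph{Comm. Math. Phys.} 214 (2000).

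\bibitem[Cha09]{Cha09} S.~Chatterjee. Fluctuations of eigenvalues and second order Poincar\'e inequalities. \emph{Probab. Theory Related Fields} 143 (2009).

\bibitem[CCK17]{CCK17} V.~Chernozhukov, D.~Chetverikov and K.~Kato. Central limit theorems and bootstrap in high dimensions. \emph{Ann. Probab.} 45 (2017).

\bibitem[CCK23]{CCK23} V.~Chernozhukov, D.~Chetverikov and Y.~Koike. Nearly optimal central limit theorem and bootstrap approximations in high dimensions. \emph{Ann. Appl. Probab.} 33 (2023).

\bibitem[CFP19]{CFP19} T.~A.~Courtade, M.~Fathi and A.~Pananjady. Existence of Stein kernels under a spectral gap, and discrepancy bounds. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 55 (2019).

\bibitem[DCT91]{DCT91} A.~Dembo, T.~M.~Cover and J.~A.~Thomas. Information theoretic inequalities. \emph{IEEE Trans. Inform. Theory} 37 (1991).

\bibitem[EMZ20]{EMZ20} R.~Eldan, D.~Mikulincer and A.~Zhai. The CLT in high dimensions: quantitative bounds via martingale embedding. \emph{Ann. Probab.} 48 (2020).

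\bibitem[FK24a]{FK24a} X.~Fang and Y.~Koike. Large-dimensional central limit theorem with fourth-moment error bounds on convex sets and balls. \emph{Ann. Appl. Probab.} 34 (2024).

\bibitem[FK24b]{FK24b} X.~Fang and Y.~Koike. Sharp high-dimensional central limit theorems for log-concave distributions. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 60 (2024).

\bibitem[Fat19]{Fat19} M.~Fathi. Stein kernels and moment maps. \emph{Ann. Probab.} 47 (2019).

\bibitem[vH25]{vH25} R.~van Handel. On the subgaussian comparison theorem. arXiv preprint, 2025.

\bibitem[HST26]{HST26} D.~M.~Hua, A.~Song and S.~Tudose. On Talagrand's convexity conjecture. arXiv:2605.10908, 2026.

\bibitem[LNP15]{LNP15} M.~Ledoux, I.~Nourdin and G.~Peccati. Stein's method, logarithmic Sobolev and transport inequalities. \emph{Geom. Funct. Anal.} 25 (2015).

\bibitem[Naz03]{Naz03} F.~Nazarov. On the maximal perimeter of a convex set in $\R^n$ with respect to a Gaussian measure. In \emph{Geometric aspects of functional analysis}, Lecture Notes in Math. 1807, Springer, 2003.

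\bibitem[Rio09]{Rio09} E.~Rio. Upper bounds for minimal distances in the central limit theorem. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 45 (2009).

\bibitem[Tal87]{Tal87} M.~Talagrand. Regularity of Gaussian processes. \emph{Acta Math.} 159 (1987).

\bibitem[Tro12]{Tro12} J.~A.~Tropp. User-friendly tail bounds for sums of random matrices. \emph{Found. Comput. Math.} 12 (2012).

\bibitem[Zha18]{Zha18} A.~Zhai. A high-dimensional CLT in $\mathcal W_2$ distance with near optimal convergence rate. \emph{Probab. Theory Related Fields} 170 (2018).

\end{thebibliography}

\end{document}
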